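\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\BC}{H^{1,1}_{\rm BC}}
\newcommand{\NA}{\overline{\rm NA}}
\newcommand{\NE}{\overline{\rm NE}}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\exc}{Exc}
\DeclareMathOperator{\Specan}{Specan}
\DeclareMathOperator{\Projan}{Projan}

\title[MMP for rank one foliations on K\"ahler varieties]{On the MMP for rank one foliations on compact K\"ahler varieties}
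\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 32J27, 37F75}

\begin{document}

\begin{abstract}
We establish the Minimal Model Program for log canonical foliations of rank one on normal compact K\"ahler varieties, in every dimension and with no condition on the singularities of the variety. The main step is a base point free theorem for transcendental classes. The foliation may also have isolated Gorenstein singularities which are not log canonical. In contrast, one singular point which is neither Gorenstein nor log canonical can obstruct a flip.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Minimal Model Program (MMP) for foliations aims to reach, by contractions and flips, either a model whose canonical class is nef or a Mori fibre space. On surfaces this was achieved by Brunella, McQuillan and Mendes (see \cite{McQ08}). McQuillan \cite{McQ04} treated log canonical rank one foliations on projective varieties with quotient singularities. Cascini and Spicer \cite{CS} treated log canonical rank one pairs on $\QQ$-factorial klt projective threefolds, where the base point free theorem is now also known \cite{CSbpf,Li25}. In higher dimension there are cone theorems \cite{BM16,CSadj,Li26}, results for log homogeneous varieties \cite{ST26}, and a uniqueness theorem for the output of the MMP \cite{CMS26}.

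These works concern projective varieties. On a compact K\"ahler manifold, Brunella \cite{Bru10} showed that a rank one foliation has rational leaves if its canonical class is not pseudo-effective. This result underlies the MMP for K\"ahler threefolds of H\"oring and Peternell \cite{HP15,HP16}.

\medskip

Here we extend the main theorems of \cite{CS} in two directions. We replace the projective klt threefold by an arbitrary normal compact K\"ahler variety, and we weaken the log canonical hypothesis on the foliation.

\subsection{Statement of main results}

Throughout, a {\bf foliated pair} $(\F,\Delta)$ consists of a rank one foliation $\F$ and a $\QQ$-divisor $\Delta\ge 0$ such that $K_\F$ and $\Delta$ are both $\QQ$-Cartier. This is automatic on a $\QQ$-factorial projective variety. We do not treat pairs for which only the sum $K_\F+\Delta$ is $\QQ$-Cartier.

\begin{defn}\label{d_adm}
A foliated pair $(\F,\Delta)$ on a normal compact K\"ahler variety $X$ is {\bf admissible} if it is log canonical outside a closed analytic subset $N\subset X$ which is disjoint from $\supp\Delta$ and such that
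\begin{enumerate}
\item[(a)] $K_\F$ is Cartier at every point of $N$; and
\item[(b)] $K_\F$ is pseudo-effective on every positive dimensional subvariety of $N$.
\end{enumerate}
\end{defn}

Log canonical pairs are admissible, with $N=\emptyset$. Our first result is a transcendental base point free theorem.

\begin{theorem}[cf. Theorem \ref{t_bpf}]
Let $(\F,\Delta)$ be an admissible pair on a normal compact K\"ahler variety $X$. Let $\alpha\in\BC(X)$ be a nef class such that $\alpha-(K_\F+\Delta)$ is K\"ahler.

Then $\alpha=f^*\alpha_Z$, where $f\colon X\to Z$ is a morphism with connected fibres onto a normal compact variety and $\alpha_Z$ is a K\"ahler class.
\end{theorem}

The proof describes $f$ explicitly near each fibre, and this yields the whole MMP.

\begin{theorem}[cf. Theorems \ref{t_flip} and \ref{t_mmp}]\label{t_main}
Let $(\F,\Delta)$ be an admissible pair on a normal compact K\"ahler variety $X$.

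Then every $(K_\F+\Delta)$-negative extremal ray can be contracted, and the corresponding flips exist. The number of steps of any $(K_\F+\Delta)$-MMP is at most the number of connected components of $\sing\F$. The output is a K\"ahler minimal model if $K_\F+\Delta$ is pseudo-effective, and a Mori fibre space otherwise.
\end{theorem}

Projectivity, $\QQ$-factoriality and klt singularities can all be preserved, so \cite[Theorems 1.1 and 1.2]{CS} are special cases. The next consequence makes no assumption on the type of the singular points.

\begin{corollary}
Let $\F$ be a rank one foliation with isolated singularities on a compact K\"ahler manifold.

Then any $K_\F$-MMP ends, after at most $\#\sing\F$ steps, with a minimal model or a Mori fibre space on a compact K\"ahler variety with cyclic quotient singularities.
\end{corollary}

Neither condition in Definition \ref{d_adm} can be dropped, even on projective varieties.

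\begin{theorem}[proved in Section \ref{s_ex}]\label{t_ex}
There are projective sixfolds $X$, rank one foliations $\F$ on $X$ and projective contractions $X\to Z$ of a single $K_\F$-negative curve $C$ which admit no flip, in each of the following situations:
\begin{enumerate}
\item $X$ is smooth and $\F$ is log canonical outside $C$;
\item $X$ is smooth except for one cyclic quotient singularity $P$, and $\F$ has isolated singularities and is log canonical outside $P$.
\end{enumerate}
\end{theorem}

\subsection{Sketch of the proof}

In \cite{CS} a foliated flip is realised as a flip of a log canonical pair $(X,D)$. That route is closed to us, since $X$ need not be log canonical, and we make no use of the classical MMP.

In Section \ref{s_cone} we show that $\alpha$ is big on every subvariety which does not lie in the union of the $\alpha$-trivial invariant curves. Theorems of Brunella and Berndtsson take the place of bend and break. Each of these curves meets $\sing\F$ at most once. In Section \ref{s_nbd} we show that near such a point $\F$ is induced by a $\CC^*$-action. By completing the nearby leaves to spheres, we extend the action to a neighbourhood of all the $\alpha$-trivial invariant curves through the point. This gives the contraction and the flip locally, and in Section \ref{s_contr} we glue them.

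Several ideas are borrowed. Linearising by means of the holonomy of a negative curve is McQuillan's method on orbifolds \cite{McQ04}, and a $\CC^*$-action on the base of a threefold flip appears in \cite[\S 5]{CS}. Both papers observe that a flip removes a component of $\sing\F$. The view of a flip as a variation of $\CC^*$-quotients goes back to Reid and Thaddeus \cite{Tha96}.

\section{Preliminary Results}

\subsection{Notations}

A variety is an irreducible and reduced complex space. From now until Section \ref{s_ex}, $X$ is a normal compact K\"ahler variety of dimension at least two and $(\F,\Delta)$ is an admissible pair on $X$.

Let $\mathcal H_X=\OO_X/i\mathbb R$ be the sheaf of real parts of holomorphic functions. The space $\BC(X)=H^1(X,\mathcal H_X)$ is finite dimensional, and its elements are represented by smooth forms with local potentials. We normalise $dd^c$ so that $dd^c\log|g|^2$ is the divisor of $g$. The K\"ahler classes form an open convex cone. Its closure is the {\bf nef cone}, and $\NA(X)$ denotes the dual cone.

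Any variety $V$ which is the image of a compact K\"ahler variety has a resolution which is a compact K\"ahler manifold \cite{Var89}. All our resolutions are of this kind. A class is {\bf pseudo-effective} (resp. {\bf big}) {\bf on} $V$ if its pull-back to a resolution contains a closed positive current (resp. a K\"ahler current). Bigness may be tested on a generically finite cover.

We use the following results.
\begin{enumerate}
\item[(F1)] A big class on a compact K\"ahler manifold contains a K\"ahler current with analytic singularities. Its polar set may be enlarged by any proper analytic subset \cite[\S\S 2--3]{DP04}.
\item[(F2)] A class on a compact K\"ahler manifold is big if it contains a closed positive current which dominates a K\"ahler form on a non-empty open set \cite[Theorem 4.7]{Bou02}.
\item[(F3)] On a compact K\"ahler variety, the effective cycles of fixed dimension and bounded volume form a compact subset of the cycle space \cite{Fuj78}.
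\item[(F4)] If $\G$ is a rank one foliation on a compact K\"ahler manifold and $K_\G$ is not pseudo-effective, then every point lies on a rational curve tangent to $\G$ \cite[Theorem 1.1]{Bru10}.
\item[(F5)] If $B_0$ is a ball and $\varphi$ is plurisubharmonic (psh) on $B_0\times\CC$, then the logarithm of the fibrewise Bergman kernel with weight $e^{-\varphi}$ is psh or identically $-\infty$ \cite[Theorem 1.1]{Ber06}.
\end{enumerate}

The next lemma is the gluing argument of \cite[Proposition 3.3]{DP04}.

\begin{lemma}\label{l_kahler}
Let $Z$ be the image of a compact K\"ahler variety and let $\beta\in\BC(Z)$ be big on every positive dimensional subvariety of $Z$.

Then $\beta$ is K\"ahler.
\end{lemma}

\begin{proof}
Fix a smooth representative $\eta$. We show, by induction on the dimension, that every closed analytic subset $V$ has a neighbourhood with a smooth strictly $\eta$-psh function. This is clear if $V$ is finite.

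By (F1), there are a nowhere dense analytic subset $V'\subset V$ containing the singular locus of $V$, and a smooth strictly $\eta$-psh function $\psi$ on $V\setminus V'$ which tends to $-\infty$ along $V'$. Let $\psi'$ be the function near $V'$ given by induction. For $c\gg0$, the regularised maximum of $\psi$ and $\psi'-c$ is a function on $V$. Locally it is the restriction of smooth strictly $\eta$-psh functions $\psi_j$, defined on finitely many open subsets of $Z$. Let $\chi_j$ be a subordinate partition of unity near $V$. For small $\epsilon>0$, a regularised maximum of the $\psi_j+\epsilon\chi_j$ is well defined near $V$ and has the required property.
\end{proof}

\subsection{Foliation singularities}

Let $r$ be the Cartier index of $K_\F$ at $P\in X$ and let $q\colon (W,o)\to(X,P)$ be the index one cover. The induced foliation is generated by a vector field $\partial$ on which $\mu_r$ acts through a faithful character. We write $P\in\sing\F$ if $\partial(\m_o)\subset\m_o$. In this case the {\bf linear part} is the induced endomorphism of $\m_o/\m_o^2$. The closed analytic set $\sing\F$ is denoted $\sing^+\F$ in \cite{CS}.

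If $P\notin\sing\F$, we may write $W=T\times\mathbb D$ and $\partial=\partial_z$, where $T$ is a normal germ and $\mu_r$ acts faithfully on both factors (cf. \cite[Lemma 2.9]{CS}). We call $W$ a {\bf chart}. The discs $\{t\}\times\mathbb D$, and their images in $X$, are {\bf plaques}. A subvariety is {\bf invariant} if it is not contained in $\sing\F$ and it contains the plaque through each of its points outside $\sing\F$.

For a prime divisor $E$ over $X$, let $a(E)$ be the discrepancy of $(\F,\Delta)$. Let $\epsilon(E)$ be $0$ if $E$ is invariant and $1$ otherwise. The pair is {\bf log canonical} on an open set if $a(E)+\epsilon(E)\ge0$ whenever the centre of $E$ meets that set. If $\nu$ is the valuation of a divisor over $W$ lying above $E$, then $a(E)+\epsilon(E)$ is a positive multiple of
\begin{equation}\label{e_disc}
-\nu(\partial)-\nu(q^*\Delta),\qquad\text{where}\quad \nu(\partial)=\min_{h\neq0}\nu(\partial h/h)
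\end{equation}
(cf. the proof of \cite[Lemma 2.8]{CS}). Every divisor over $W$ whose centre is a point arises in this way.

\begin{lemma}\label{l_adm}
Set up as above. Then
\begin{enumerate}
\item in a chart, $q^*\Delta$ contains no plaque and its restriction to each plaque has coefficients at most one;
\item $\supp\Delta\cap\sing\F=\emptyset$;
\item at a point of $\sing\F$, either $r=1$ or the linear part is not nilpotent; and
\item $K_\F+\Delta$ is pseudo-effective on every positive dimensional subvariety $V\subset\sing\F$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first three claims are trivial along $N$, so we may assume that the pair is log canonical. If (1) fails at $(t,0)$, choose a divisorial valuation $\nu_T$ centred at $t\in T$ and set $\nu(\sum a_jz^j)=\min_j(M\nu_T(a_j)+j)$ for an integer $M\gg0$. Then $\nu(\partial)=-1$ and $\nu(q^*\Delta)>1$, so \eqref{e_disc} is negative. If $P\in\sing\F$, the flow of $\partial$ lifts to the normalised blow up of $o$ and preserves its exceptional divisors. These have $\nu(\partial)\ge0$, which gives (2). Claim (3) is \cite[Fact I.ii.4]{MP13}: a singular vector field on a normal germ is log canonical if and only if its linear part is not nilpotent.

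For (4) we may assume that $V\not\subset N$. Let $k$ be a multiple of the global index of $K_\F$. The trace of the $k$-th power of the linear part is a section of $kK_\F$ on a dense Zariski open subset of $V$. It is non-zero for some $k$, since the linear part is not nilpotent at a general point. It is locally bounded on $V$, because the eigenvalues are among those of an extension of $\partial$ to an ambient manifold. Hence it extends to a resolution of $V$, and we conclude by (2).
\end{proof}

\subsection{Adjunction}\label{s_adj}

We recall the form of adjunction that we need (cf. \cite{CSadj}). Let $V$ be an invariant subvariety, $\pi\colon Y\to V$ a resolution and $\G$ the induced foliation on $Y$. The tensors $\partial^{\otimes r}$ restrict to meromorphic sections of $T_\G^{\otimes r}$. Their divisors define a $\QQ$-divisor $\Theta_0$ with
\[
\pi^*K_\F=K_\G+\Theta_0 .
\]
Derivations extend to normalisations \cite{Sei66}, so $(\partial h)^r$ is holomorphic for every local holomorphic function $h$ on the normalisation $V^\nu$. Thus the negative part of $\Theta_0$ is exceptional over $V^\nu$.

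Psh functions on a normal space extend across subsets of codimension two. Therefore, if $\beta\in\BC(X)$ and $E\ge0$ is exceptional over $V^\nu$, then
\begin{equation}\label{e_exc}
\Xi\ge[E]\quad\text{for every closed positive current }\Xi\text{ in }\pi^*\beta+E.
\end{equation}

Now let $V=C$ be a curve and fix a point of $C^\nu$. Choose a branch above it in the index one cover. Let $t$ be a parameter on the normalised branch and $e$ its ramification index over $C^\nu$. If $\partial$ restricts to a unit times $t^p\partial_t$, then the coefficient of $\Theta_0$ at this point is $1+(p-1)/e$. This equals $1-1/r$ outside $\sing\F$. Over $\sing\F$ we have $p\ge1$, so the coefficient is at least one. As $\Delta\cdot C\ge0$ by Lemma \ref{l_adm}, taking degrees gives:

\begin{lemma}\label{l_curve}
Let $C$ be an invariant curve with $(K_\F+\Delta)\cdot C<0$.

Then $C$ is rational, $-2\le K_\F\cdot C\le (K_\F+\Delta)\cdot C$, and either
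\begin{enumerate}
\item $C$ is disjoint from $\sing\F$, and the orbifold structure given by the charts has finite fundamental group; or
\item exactly one point of $C^\nu$ lies over $\sing\F$, and its complement is the orbifold $\CC/\mu_k$ for some $k\ge1$.
\end{enumerate}
\end{lemma}

\subsection{Reeb stability}\label{s_reeb}

Let $\Sigma$ be $\PP^1$ or a closed disc. Let $\Sigma\to X\setminus\sing\F$ be a holomorphic map which, near each point, lifts to an isomorphism onto the central plaque of a chart. At all but finitely many points of $\Sigma$ the chart maps are local isomorphisms, so the charts glue uniquely to a germ $\mathcal S$ along $\Sigma$ with a map to $X$. Since $\Sigma$ is simply connected, the local projections glue to a smooth morphism $\mathcal S\to T$ with central fibre $\Sigma$. We call $\mathcal S$ the {\bf tube} of $\Sigma$ (cf. \cite[\S 3.1]{CS}).

\section{The cone theorem}\label{s_cone}

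We work in the following set up. Let $\alpha$ be a nef class such that $\omega=\alpha-(K_\F+\Delta)$ is K\"ahler. By Lemma \ref{l_adm}(4), $\alpha$ is big on every positive dimensional subvariety of $\sing\F$. A {\bf null curve} is an invariant curve $C$ with $\alpha\cdot C=0$. By Lemma \ref{l_curve} it satisfies $\omega\cdot C\le2$.

\begin{lemma}\label{l_limit}
Any sequence of null curves has a subsequence converging to a connected cycle whose components are null curves. In particular, the union of the null curves is closed.
\end{lemma}

\begin{proof}
A limit exists by (F3). Since $\alpha$ is nef, its components are $\alpha$-trivial, and so they are not contained in $\sing\F$. They are invariant because a limit of plaques is a plaque.
\end{proof}

The following is a variant, for rational curves, of the positivity of relative adjoint classes used in \cite{HP15,CH20}.

\begin{lemma}\label{l_ruled}
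Let $p\colon Y\to B$ be a surjective morphism of compact K\"ahler manifolds whose general fibre $\ell$ is $\PP^1$, and let $\G$ be the induced foliation. Let $\Theta\ge0$ be a $\QQ$-divisor such that $\Theta|_\ell$ has coefficients less than one. Let $\eta$ be a smooth closed semi-positive form with $(K_\G+\Theta+\eta)\cdot\ell=0$.

Then $K_\G+\Theta+\eta$ contains a closed positive current $\Xi$. Moreover, if $\eta_0$ is a K\"ahler form on a small ball around a general point of $B$ and $\eta\ge p^*\eta_0$ over this ball, then $\Xi\ge p^*\eta_0$ there.
\end{lemma}

\begin{proof}
Let $B^\circ$ be a dense Zariski open set over which $p$ is smooth and $\supp\Theta$ is \'etale. Over a small ball $B_0\subset B^\circ$ write $Y=B_0\times\PP^1$, with $\Theta$ disjoint from $B_0\times\{\infty\}$. The degree identifies $H^1(B_0\times\PP^1,\mathcal H)$ with $\mathbb R$. So $\eta+[\Theta]$ is the curvature of a singular metric $e^{-\varphi}$ on $-K_{Y/B}$, and $\varphi$ is unique up to a pluriharmonic function on $B_0$.

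On $B_0\times\CC$ the function $\varphi$ is psh and grows like $4\log|z|$. The fibrewise Bergman spaces thus consist of the constants, and (F5) shows that $\psi(b)=-\log\int_\CC e^{-\varphi(b,\cdot)}$ is psh. The fibrewise probability measures $e^{\psi-\varphi}$ do not depend on any choice. They define a metric on $K_\G$ over $B^\circ$, and hence a current $\Xi=p^*dd^c\psi\ge0$ there. Subtracting a potential of $\eta_0$ from $\varphi$ proves the last claim.

It remains to extend $\Xi$. On a flow box of $\G$, let $\varphi_0$ be a psh potential of $\eta+[\Theta]$, and write the density of our measures on the plaques as $e^{u-\varphi_0}$. Then $u$ is a potential of $\Xi$. A general plaque has measure at most one and $\varphi_0$ is bounded above, so the integrals of $e^u$ over general plaques are uniformly bounded. By the mean value inequality, $u$ is locally bounded above. Hence it extends as a psh function to the flow box, and then across $\sing\G$, which has codimension at least two.
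\end{proof}

\begin{proposition}\label{p_null}
Set up as above. Let $V\subset X$ be a positive dimensional subvariety on which $\alpha$ is not big.

Then $V$ is contained in the union of the null curves.
\end{proposition}

\begin{proof}
We know that $V\not\subset\sing\F$. Assume first that $V$ is invariant, and use the notation of \S\ref{s_adj}. Since $V\not\subset\supp\Delta$, the class $\alpha-K_\F=\Delta+\omega$ is big on $V$. Thus $K_\F+c\alpha$ is not pseudo-effective on $V$ for any $c\ge0$. By \eqref{e_exc}, neither is $K_\G+c\pi^*\alpha$, on any resolution.

Taking $c=0$, (F4) shows that the leaves of $\G$ are rational curves. By (F3) they form a compact family, so on a suitable resolution $\G$ is induced by a fibration with general fibre $\ell\simeq\PP^1$. Suppose that $d=\pi^*\alpha\cdot\ell>0$. Then $\frac2d\pi^*\alpha$ is a limit of K\"ahler classes of degree two on $\ell$. Lemma \ref{l_ruled} shows that $K_\G+\frac2d\pi^*\alpha$ is pseudo-effective, a contradiction. Hence $d=0$, and Lemma \ref{l_limit} concludes this case.

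\medskip

For general $V$ we use a transcendental form of the tangency formula (cf. \cite{BM16,CSadj}). In each index one cover let $V'$ be a resolution of the preimage of $V$, and consider the germ along $\{z=0\}$ of
\[
\Phi\colon V'\times\CC\to X,\qquad \Phi(x,z)=q(\exp(z\partial)x).
\]
For a closed analytic set $A\subset X$, the points whose local trajectory lies in $A$ form an analytic set. Indeed, it is cut out by the functions $\partial^jg$, with $g$ in the ideal of $q^{-1}(A)$. So if one branch of one of the maps $\Phi$ lands in $A$, then all of them do. For the same reason, the smallest such $A$ is an invariant subvariety $V_1\supset V$. If $\alpha$ is not big on $V_1$, we are done by the first case. Otherwise $\alpha-\epsilon\omega$ is big on $V_1$ for some $\epsilon>0$, and we derive a contradiction.

Let $\beta\in\BC(X)$, and let $\Xi$ be a closed positive current with analytic singularities in the pull-back of $\beta$ to a resolution of $V_1$. By the minimality of $V_1$, each $\Phi$ lifts meromorphically to this resolution and does not land in the polar set. Thus $\Phi^*\Xi$ is a closed positive current. Its generic Lelong number $j$ along $\{z=0\}$ is the same on all branches, since $V$ is irreducible. If $\varphi$ is a local potential, then $\varphi-j\log|z|^2$ is psh. Its restriction to $\{z=0\}$ is not identically $-\infty$, because the singularities are analytic. Replacing $\partial$ by $h\partial$ replaces $z$ by $z/h+O(z^2)$. Hence these restrictions are the potentials of a positive current in the class $\beta+jK_\F$. They are $\mu_r$-invariant and locally bounded above, so they descend to a resolution of $V$. Thus $\beta+jK_\F$ is pseudo-effective on $V$.

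We apply this to $\alpha-\epsilon\omega$, using (F1), and to $\Delta$, using Lemma \ref{l_adm}(1). We find $j\ge0$ and $a\in[0,1]$ such that
\[
\alpha-\epsilon\omega+jK_\F\qquad\text{and}\qquad \Delta+aK_\F=\alpha-\omega-(1-a)K_\F
\]
are pseudo-effective on $V$. Some non-trivial combination with non-negative coefficients eliminates $K_\F$. It follows that $\alpha$ is big on $V$, a contradiction.
\end{proof}

\begin{theorem}\label{t_cone}
There are invariant rational curves $C_i$ with $0<-(K_\F+\Delta)\cdot C_i\le2$ such that
\[
\NA(X)=\NA(X)_{K_\F+\Delta\ge0}+\sum_i\mathbb R_+[C_i].
\]
Every $(K_\F+\Delta)$-negative extremal ray is cut out by a nef class $\alpha$ such that $\alpha-(K_\F+\Delta)$ is K\"ahler. If $X$ is projective, the same holds for $\NE(X)$, with $\alpha$ the class of a Cartier divisor.
\end{theorem}

\begin{proof}
Let the $C_i$ represent the classes of all $(K_\F+\Delta)$-negative invariant curves. For any K\"ahler class $\kappa$, those with $(K_\F+\Delta+\kappa)\cdot C_i\le0$ satisfy $\kappa\cdot C_i\le2$, so by (F3) there are finitely many of them. Thus the rays are locally finite in the negative half-space, and the right hand side is a closed cone $\mathcal C$.

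If $\mathcal C\ne\NA(X)$, there is a nef class $\alpha$ which is not K\"ahler and is positive on $\mathcal C\setminus\{0\}$. After rescaling $\alpha$, the class $\alpha-(K_\F+\Delta)$ is positive on $\NA(X)\setminus\{0\}$, hence K\"ahler. There are no null curves, so $\alpha$ is K\"ahler by Proposition \ref{p_null} and Lemma \ref{l_kahler}, a contradiction.

Local finiteness gives a supporting class for each negative extremal ray, which we rescale as before. In the projective case we argue in the same way with $\mathbb R$-Cartier divisors. The rays are then rational, so the supporting class may be chosen integral.
\end{proof}

\section{The neighbourhood of a null curve}\label{s_nbd}

\subsection{Producing a circle action}

Let $C$ be a curve as in Lemma \ref{l_curve}(2), passing through $P\in\sing\F$. Let $C'$ be a branch of $q^{-1}(C)$ at $o$.

\begin{lemma}\label{l_simple}
The vector field $\partial$ has a simple zero on the normalisation of $C'$.
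\end{lemma}

\begin{proof}
In the notation of \S\ref{s_adj} we have $K_\F\cdot C=(p-1)/e-1/k$. So $\lambda=k(p-1)/e$ lies in $[0,1)$, and we must show that $\lambda=0$. This is clear if $r=1$. Otherwise we assume that $\lambda>0$ and prove that the linear part is nilpotent, contradicting Lemma \ref{l_adm}(3).

Let $\gamma\colon\PP^1\to C$ extend the orbifold cover $\CC\to\CC/\mu_k$, and let $s$ be the coordinate on $\CC$. Along $C'$, the field $\partial$ is a unit of $\OO'=\CC\{s^{-1/e}\}$ times $s^{1-\lambda}\partial_s$.

Fix $j\ge0$ and let $\mathcal I$ be the ideal of $C$. Define a vector bundle $\mathcal E$ on $\PP^1$ as follows. Away from $s=0$ it is $\gamma^*(\mathcal I^j/\mathcal I^{j+1})$ modulo torsion, and at $s=0$ we use instead the ideal of the central plaque of the chart. The foliation induces a connection $\nabla$ on $\mathcal E$, which is holomorphic on $\CC$.

Let $I\subset\OO_{W,o}$ be the ideal of $C'$ and consider the quotient of symbolic powers $M_j=I^{(j)}/I^{(j+1)}$. It is a finite torsion free module over $\OO_{W,o}/I$, and $q$ is a local isomorphism along $C'\setminus\{o\}$. Hence $M_j$ embeds in $\mathcal E_\infty\otimes\operatorname{Frac}\OO'$ and spans an $\OO'$-lattice stable under $\nabla_\partial$. In particular $\nabla$ is meromorphic at infinity. With respect to this lattice, $\nabla_{\partial_s}$ raises the order of vanishing in $1/s$ by at least $1-\lambda$. But the order at infinity of a non-zero algebraic section of $\mathcal E|_\CC$ is bounded above. So $\nabla_{\partial_s}$ is locally nilpotent on these sections, and $\mathcal E|_\CC$ has an algebraic horizontal frame.

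In this frame $\nabla_\partial$ acts on the coefficients, and raises their order by at least $\lambda>0$. Thus $\partial$ is topologically nilpotent on every $M_j$. Since the completion of $\OO_{W,o}$ is a domain, Chevalley's lemma gives $I^{(j)}\subset\m_o^2$ for $j\gg0$. So $\OO_{W,o}/\m_o^2$ has a finite $\partial$-stable filtration whose graded pieces are finite length quotients of the $M_j$. It follows that $\partial$ is nilpotent on it.
\end{proof}

\begin{proposition}\label{p_circle}
Set up as above.

Then some unit multiple of $\partial$ generates an effective action of $S^1$ on $(W,o)$. Moreover, $r\le2$.
\end{proposition}

\begin{proof}
By Lemma \ref{l_simple} the flow of $\partial$ is periodic on $C'$, and the holonomy of $\CC/\mu_k$ is finite. Choose a period $\tau_0\ne0$ such that the corresponding loops in $C'\setminus\{o\}$ have trivial holonomy. Consider the germ at $(o,\tau_0)$ of
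\[
\Pi=\{(x,\tau)\in W\times\CC\mid \exp(\tau\partial)x=x\}.
\]
Near $(x,\tau_0)$, for $x\in C'\setminus\{o\}$, the set $\Pi$ is the graph of a function on $W$. So $\Pi$ has an irreducible component $\Pi_0$ of dimension $\dim W$ on which $\partial$ does not vanish identically.

Embed $W$ in an affine space and extend $\partial$. Let $J$ be the Jacobian matrix of the extension at $o$. Suppose that $x_n\to o$, that $\partial(x_n)\ne0$, and that $\tau_n\neq 0$ is a period of $x_n$ with $\tau_n\to\tau$. We claim that $\tau J$ has an eigenvalue in $2\pi i\mathbb Z\setminus\{0\}$. Indeed, the functions
\[
v_n(\theta)=\partial(\exp(\theta\tau_n\partial)x_n)/\|\partial(x_n)\|,\qquad\theta\in\mathbb R/\mathbb Z,
\]
have mean zero and solve the linearised equation. A subsequence converges to a non-zero periodic solution of $v'=\tau Jv$ with mean zero. Any non-zero Fourier coefficient of $v$ is an eigenvector of the required kind.

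By the claim, the fibre of $\Pi_0$ over $o$ is discrete, so $\Pi_0\to W$ is finite. The claim also excludes small non-zero periods. Hence a point near $o$ which is not a zero of $\partial$ has at most one period near $\tau_0$. As $W$ is normal, $\Pi_0$ is the graph of a holomorphic function $\tau$. By uniqueness, $\tau$ is constant along trajectories. So the flow of $\tau\partial$ has period one, and we divide by its kernel.

Finally, the eigenvalues of the linear part of $\partial$ lie on a real line and are not all zero. They are permuted by multiplication by $\mu_r$, so $r\le2$.
\end{proof}

\subsection{Local models}\label{s_models}

Embed $(W,o)$ equivariantly in a representation of $S^1$. Its ideal is generated by eigenfunctions. So $(W,o)$ is the germ of a normal Stein variety with an effective $\CC^*$-action (cf. \cite{Sno82}), which we also denote by
\[
W=\Specan_B\bigoplus_{j\in\mathbb Z}\A_j .
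\]
Here $B=W/\!/\CC^*$ may be shrunk freely, and $\A_j$ consists of the functions with $g(y\cdot x)=y^jg(x)$. The map $q$ is only defined near $o$.

Let $W^+$ (resp. $W^-$) be the set of $x$ such that $y\cdot x\to o$ as $y\to0$ (resp. $y\to\infty$). If $r=2$, the involution sends $\partial$ to $-\partial$, and so it exchanges the germs of $W^+$ and $W^-$. The varieties
\[
W_{\ge}=\Specan_B\A_{\ge0}\qquad\text{and}\qquad W_{\le}=\Specan_B\A_{\le0}
\]
are normal, being quotients of $W\times\CC$, and $W$ maps to both.

Assume that $\A_{>0}\ne0$. The action on $W^\circ=W\setminus V(\A_{>0})$ is proper, and its quotient $Q^+=\Projan_B\A_{\ge0}$ surjects onto $B$. Near an orbit with stabiliser $\mu_k$ we have $W^\circ=(T\times\CC^*)/\mu_k$, via $(t,y)\mapsto y\cdot t$. Here $T$ is a slice, on which $\mu_k$ acts faithfully. We use three constructions.

\begin{enumerate}
\item[(M1)] Adding $y=0$ to each orbit of $W^\circ$ gives $\widetilde W_{\ge}=W^\circ\cup Q^+$. This is the weighted blow up of $B$ in $W_\ge$, and $-Q^+$ is ample over $W_\ge$. By normality, the fibre $\PP^+=(W^+\setminus\{o\})/\CC^*$ over $o$ is connected. Likewise, a holomorphic function near $\PP^+$ descends to $W_\ge$, and so defines a germ on $(W,o)$.

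\item[(M2)] Adding $y=\infty$ instead gives $\overline W{}^+=W\cup Q^+=\Projan\bigoplus_{k\ge0}\A_{\le k}$, which is projective over $W_\le$. The non-trivial fibres correspond to the fixed points $o'\in W$. Each is a cone, the union of the closures of the orbits which tend to $o'$ as $y\to0$. We write $\Gamma^+$ for the cone with vertex $o$.

\item[(M3)] If also $\A_{<0}\neq0$, we define $Q^-$, $\widetilde W_\le$ and $\Gamma^-$ by reversing the action. Then $\overline W=W\cup Q^+\cup Q^-=\Projan_B\bigoplus_{k\ge0}\bigoplus_{|j|\le k}\A_j$ is projective over $B$. A fibre is either the closure of one orbit or the union of two cones with a common vertex.
\end{enumerate}

\subsection{The normal form}

We return to the set up of Section \ref{s_cone}. Call two points {\bf equivalent} if they are equal or joined by a chain of null curves. Distinct invariant curves meet only in $\sing\F$. So, by Lemma \ref{l_curve}, an equivalence class is a point, a null curve disjoint from $\sing\F$, or the union of the null curves through one point of $\sing\F$.

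\begin{proposition}\label{p_model}
Let $\Gamma$ be an equivalence class which is not a point.

Then $\Gamma$ is the central fibre of a proper morphism $U\to U_0$, where $U$ is a neighbourhood of $\Gamma$ in $X$, of one of the following types:
\begin{enumerate}
\item[(I)] $(T\times\PP^1)/G\to T/G$, with $G$ finite;
\item[(II)] $\overline W{}^+\to W_\le$, over a neighbourhood of $o$;
\item[(III)] $\overline W/G\to B/G$, with $|G|\le2$.
\end{enumerate}
The foliation is induced by the projection in type (I) and by the action otherwise.

Moreover, let $\beta$ be a class in $\BC(U)$ or a line bundle on $U$, of degree zero on the null curves in $\Gamma$. Then a positive multiple of $\beta$ is trivial near $\Gamma$.
\end{proposition}

\begin{proof}
Suppose that $\Gamma$ is disjoint from $\sing\F$. The local groups of the orbifold $\Gamma$ act faithfully on the transversal, so they inject into its holonomy group, and hence into its finite fundamental group $G$. Thus $\Gamma=\PP^1/G$. The tube of $\PP^1\to\Gamma$ is $T\times\PP^1$, and $G$ acts on it by uniqueness. The map $(T\times\PP^1)/G\to X$ is a local isomorphism and is injective on the central fibre. So it is an open embedding near that fibre, and we have type (I).

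Now let $P\in\Gamma\cap\sing\F$. By Lemma \ref{l_simple}, each branch of the preimage in $W$ of a null curve is the closure of an orbit in $W^+$ or $W^-$. We call these orbits null. We may assume that $W^+$ contains one.

\medskip

\emph{Step 1: completing the leaves to spheres.} Let $x\in W^+$ be a point of a null orbit, close to $o$. Let $\mu_k$ be its stabiliser, $T$ a slice and $C$ the corresponding null curve. The map $q$ is injective on this orbit near $o$, since for $r=2$ the involution exchanges $W^+$ and $W^-$. The holonomy of the orbit around $o$ has order $k$. Hence $C\setminus\{P\}=\CC/\mu_k$ for the same $k$, and the map $y\mapsto q(y\cdot x)$ identifies $\{0<|y|<2\}$ with a neighbourhood of infinity in the cover $\CC$.

Let $\Sigma\subset\CC$ be the closed disc bounded by $\{|y|=1\}$. Near its boundary, the tube of $\Sigma$ is given by $(t,y)\mapsto q(y\cdot t)$. We glue the tube to $T\times\{|y|\le1\}$ and obtain a smooth proper family $\mathcal P\to T$ of spheres, with a section $\{y=0\}$ and an action of $\mu_k$. After shrinking $T$ we have $\mathcal P\simeq T\times\PP^1$. Near $\mathcal P_x\setminus\{y=0\}$ there is a local isomorphism from $\mathcal P/\mu_k$ to $X$.

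\medskip

\emph{Step 2: all the orbits in $W^+\setminus\{o\}$ are null.} For $t\in T\cap W^+$ the map to $X$ is defined on the whole sphere $\mathcal P_t$ and varies continuously with $t$. Its image is therefore a null curve. So the null orbits form an open subset of $\PP^+$. This subset is closed by Lemma \ref{l_limit}, and $\PP^+$ is connected. The same argument shows that the corresponding null curves are numerically proportional.

\medskip

\emph{Step 3: extending $q$.} On each sphere $\mathcal P_t$ there is a unique projective coordinate $y'$ with $y'=y+O(y^3)$. A change of $x$ or of the slice multiplies $y$ and $y'$ by the same function of $t$. Hence the ratios $y'/y$ glue to a holomorphic function $u$ near $\PP^+$ in $\widetilde W_\ge$. By (M1) we may view $u$ as a germ on $(W,o)$, with $u(o)=1$. The map $h(w)=u(w)\cdot w$ is an automorphism of $(W,o)$ which preserves the foliation, and $h(y\cdot t)=y'\cdot t$.

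The coordinate $y'$ identifies $(\mathcal P\setminus\{y=0\})/\mu_k$ with the open subset $(T\times(\PP^1\setminus\{0\}))/\mu_k$ of $\overline W{}^+$. Under this identification the map to $X$ from Step 1 agrees with $q\circ h^{-1}$ near $o$. By analytic continuation along the orbit closures, these maps glue. Thus $q\circ h^{-1}$ extends to a map $\Psi$ from a neighbourhood of $\Gamma^+$ in $\overline W{}^+$ to $X$, which is a local isomorphism along $\Gamma^+\setminus\{o\}$. It is injective on $\Gamma^+$, because a null curve has only one branch at $P$ and distinct null curves in $\Gamma$ meet only at $P$.

If $W^-$ contains no null orbit, then $r=1$ and $\Psi(\Gamma^+)=\Gamma$. So $\Psi$ is an open embedding near $\Gamma^+$, and we have type (II).

\medskip

\emph{Step 4: null orbits on both sides.} Otherwise we repeat Steps 1--3 for $W^-$, with $q$ replaced by $q\circ h^{-1}$. The new automorphism $h_-$ and its inverse have the form $w\mapsto u_-(w)\cdot w$, with $u_-$ a germ on $W_\le$. By (M2) such a germ is defined near $\Gamma^+$ and equals one on it. So $h_-$ extends to an automorphism of the germ of $\overline W{}^+$ along $\Gamma^+$. Hence $q\circ h^{-1}\circ h_-^{-1}$ extends to a neighbourhood of $\Gamma^+\cup\Gamma^-$ in $\overline W$.

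If $r=1$ this extension is an open embedding, as before. If $r=2$ it is finite of degree two over a neighbourhood of $\Gamma$. It is then the quotient by an involution, which descends to $B$. This is type (III).

\medskip

\emph{Step 5: triviality of $\beta$.} View $\beta$ as a torsor under $\OO/\Lambda$, where $\Lambda$ is $i\mathbb R$ or $2\pi i\mathbb Z$. By taking norms, it suffices to trivialise its pull-back to $T\times\PP^1$, $\overline W{}^+$ or $\overline W$ near the central fibre. Near a fibre of $T\times\PP^1\to T$ such torsors are classified by their degree. This settles type (I).

In the other cases, choose a section $e$ of $\beta$ near $o$. Use it to glue the pull-back of $\beta$ to the tube of $\Sigma$ with the trivial torsor on $T\times\{|y|\le1\}$. The resulting torsor on $\mathcal P$ has degree zero, so it has a unique section which agrees with $e$ along $\{y=0\}$. Near $\{y=0\}$ this section is $e+v$, for a unique holomorphic function $v$ vanishing on $\{y=0\}$. As in Step 3, the functions $v$ define a germ on $W_\ge$, and $e+v$ extends along $\Gamma^+$.

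In type (III) we apply the same argument to $e+v$ on the other side. The second correction is a germ on $W_\le$, so it is defined near $\Gamma^+$ too. We obtain a section near $\Gamma^+\cup\Gamma^-$.
\end{proof}

\section{Contractions and flips}\label{s_contr}

\subsection{The base point free theorem}

\begin{theorem}\label{t_bpf}
Let $\alpha\in\BC(X)$ be a nef class such that $\alpha-(K_\F+\Delta)$ is K\"ahler.

Then there is a morphism $f\colon X\to Z$ with connected fibres onto a normal compact variety such that
\begin{enumerate}
\item every class in $\BC(X)$, and every $\QQ$-line bundle, of degree zero on the curves contracted by $f$ is a pull-back from $Z$; and
\item $\alpha=f^*\alpha_Z$ for a K\"ahler class $\alpha_Z$.
\end{enumerate}
If $\alpha$ is the class of a line bundle, then this bundle is semi-ample and $Z$ is projective.
\end{theorem}

\begin{proof}
Let $U\to U_0$ be as in Proposition \ref{p_model}, shrunk so that $\alpha|_U=0$. By \S\ref{s_models}, any two points of a fibre are joined by a chain of invariant curves in $U$, and these are null. After shrinking $U_0$ again, every null curve which meets $U$ lies in a fibre. Indeed, by Lemma \ref{l_limit}, null curves with points tending to $\Gamma$ accumulate only on $\Gamma$. They therefore eventually lie over a Stein open subset of $U_0$. Thus the fibres of $U\to U_0$ are exactly the equivalence classes which meet $U$.

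The union of the null curves is closed, so every class has a basis of saturated neighbourhoods. Hence the quotient $f\colon X\to Z$ by the equivalence relation is Hausdorff. With the sheaf $f_*\OO_X$ it is a normal compact variety, locally isomorphic to $X$ or to some $U_0$.

We have $f_*\OO_X^*=\OO_Z^*$ and $f_*\mathcal H_X=\mathcal H_Z$. For the latter, a section of $\mathcal H_X$ near a fibre is constant on it. Its local conjugates can thus be normalised to vanish on the fibre, and then they glue. Now (1) follows from the last part of Proposition \ref{p_model}. In particular, $\alpha=f^*\alpha_Z$.

By Lemma \ref{l_kahler}, it remains to show that $\alpha_Z$ is big on every positive dimensional subvariety $V_Z\subset Z$. If the fibre over a general point of $V_Z$ is a point, this follows from Proposition \ref{p_null}. If $V_Z\subset f(\sing\F)$, it follows from Lemma \ref{l_adm}(4), because $f$ is injective on $\sing\F$.

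Otherwise the general fibre over $V_Z$ is of type (I), and these fibres sweep out an invariant subvariety $V$. Take resolutions $\pi\colon Y\to V$ and $B'\to V_Z$ such that $f$ induces a morphism $p\colon Y\to B'$. Its general fibre $\ell$ is $\PP^1$. Choose a small rational $\epsilon>0$ such that $\omega+\epsilon\Delta$ contains a K\"ahler form $\eta$, and write
\[
\pi^*(K_\F+(1-\epsilon)\Delta)=K_\G+\Theta-E,
\]
with $\Theta,E\ge0$ having no common components. By \S\ref{s_adj} and Lemma \ref{l_adm}(1), the coefficients of $(\Theta-E)|_\ell$ have the form $1-(1-a)/r$ with $0\le a<1$. So $E$ is vertical, and it is exceptional over $V^\nu$.

Since $f$ is proper, locally over $Z$ the form $\eta$ dominates the pull-back of a K\"ahler form. Lemma \ref{l_ruled} and \eqref{e_exc} thus give a closed positive current in $\pi^*\alpha=p^*\alpha_Z$ which dominates the pull-back of a K\"ahler form on a ball in $B'$. Its potential is constant on the fibres of $p$, so the current is a pull-back from $B'$. By (F2), $\alpha_Z$ is big on $V_Z$. This proves (2).

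The last claim follows from (1), (2) and the Kodaira--Grauert embedding theorem.
\end{proof}

\subsection{Flips}

\begin{theorem}\label{t_flip}
Set up as in Theorem \ref{t_bpf}. Assume that $f$ is bimeromorphic and not an isomorphism.

Then there is a small projective morphism $X^+\to Z$, possibly an isomorphism, from a normal variety such that the induced pair $(\F^+,\Delta^+)$ is a foliated pair and $K_{\F^+}+\Delta^+$ is ample over $Z$. Moreover,
\begin{enumerate}
\item $\sing\F\cap\exc f$ is a non-empty union of connected components of $\sing\F$, and $\sing\F^+=\sing\F\setminus\exc f$;
\item every germ of $X^+$ over $f(\exc f)$ is a quasi-\'etale cyclic quotient of a germ of $X$, at a point which may be taken arbitrarily close to $\sing\F$; and
\item $X^+$ is K\"ahler and $(\F^+,\Delta^+)$ is admissible. It is log canonical if $(\F,\Delta)$ is.
\end{enumerate}
\end{theorem}

\begin{proof}
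Since $f$ is bimeromorphic, each non-trivial fibre $\Gamma$ is of type (II) with $\A_{>0}\ne0$ and $\A_{<0}\ne0$. We claim that locally the required diagram is
\[
\overline W{}^+\longrightarrow W_\le\longleftarrow\widetilde W_\le .
\]
The exceptional locus of the second map lies in the prime divisor $Q^-$, over the image in $B$ of the fixed locus. This image is a proper subset of $B$: a weight zero product of non-zero elements of $\A_{>0}$ and $\A_{<0}$ vanishes on it. So the second map is small.

The variety $\widetilde W_\le$ is covered by quotients $(T\times\CC)/\mu_k$, where $T$ is a slice and $\mu_k$ acts faithfully on both factors. These are charts, so $\F^+$ has no singular point on $\widetilde W_\le$. The germs of $T\times\CC$ are germs of $W$, which gives (2). The generator of the action vanishes simply along $Q^-$ and nowhere else. Hence $K_{\F^+}\sim-Q^-$ is $\QQ$-Cartier and relatively ample.

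The null curves in $\Gamma$ are numerically proportional, and both $K_\F$ and $K_\F+\Delta$ are negative on them. By Proposition \ref{p_model}, $K_\F+\Delta\sim_\QQ cK_\F$ near $\Gamma$ for a rational $c>0$. The same relation holds on $\widetilde W_\le$. So $\Delta^+$ is $\QQ$-Cartier and $K_{\F^+}+\Delta^+$ is relatively ample, which proves the claim. A small model with this property is unique (cf. \cite[Lemma 6.2]{KM98}). Therefore the local models glue to a variety $X^+$ which is projective over $Z$, and hence K\"ahler.

Near $\Gamma$ the set $\sing\F$ is the fixed locus of the action, and by (M2) each fixed point lies in a non-trivial fibre. Thus $\sing\F\cap\exc f$ is open and closed in $\sing\F$, and (1) follows.

We turn to (3). The pair $(\F,\Delta)$ is log canonical at the points of $N\setminus\sing\F$, as we see by taking $h=z$ in \eqref{e_disc}. It is also log canonical at the points of $\sing\F\cap\exc f$, by taking for $h$ an eigenfunction of non-zero weight. So we may replace $N$ by the closed analytic set $(N\cap\sing\F)\setminus\exc f$, near which $X\dashrightarrow X^+$ is an isomorphism. By the negativity lemma discrepancies do not decrease (cf. \cite[Lemma 3.38]{KM98}), and (3) follows.
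\end{proof}

\begin{remark}
Condition (b) of Definition \ref{d_adm} was used only to ensure that $\alpha$ is big on the subvarieties of $N$. Whenever $\alpha$ has this property, the contraction and the flip exist without (b). This applies to any rank one foliation on a compact K\"ahler manifold, with $N=\sing\F$.
\end{remark}

\section{Running the MMP}

Let $R$ be a $(K_\F+\Delta)$-negative extremal ray of $\NA(X)$. Theorems \ref{t_cone} and \ref{t_bpf} give a morphism $f\colon X\to Z$ which contracts exactly the curves with class in $R$. If $\dim Z<\dim X$, then $f$ is a {\bf Mori fibre space}. Otherwise a {\bf step} of the MMP replaces $X$ by the variety $X^+$ of Theorem \ref{t_flip}.

\begin{theorem}\label{t_mmp}
Let $(\F,\Delta)$ be an admissible pair on a normal compact K\"ahler variety $X$, and let $n$ be the number of connected components of $\sing\F$.

Then every $(K_\F+\Delta)$-MMP stops after at most $n$ steps, with an admissible pair $(\F',\Delta')$ on a normal compact K\"ahler variety $X'$. Moreover,
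\begin{enumerate}
\item if $K_\F+\Delta$ is pseudo-effective then $K_{\F'}+\Delta'$ is nef, and otherwise $X'$ admits a Mori fibre space;
\item every germ of $X'$ is a quasi-\'etale cyclic quotient of a germ of $X$, so $X'$ is klt if $X$ is; and
\item if $X$ is projective, the same holds for the MMP defined by the rays of $\NE$. All its varieties are projective, and they are $\QQ$-factorial if $X$ is.
\end{enumerate}
\end{theorem}

\begin{proof}
The bound follows from Theorem \ref{t_flip}(1). At the end, either $K_{\F'}+\Delta'$ is nef or there is a Mori fibre space. On a common resolution, the pull-back of $K_\F+\Delta$ exceeds that of $K_{\F'}+\Delta'$ by an effective divisor which is exceptional over $X'$. So one of these classes is pseudo-effective if and only if the other is. A Mori fibre space is covered by negative curves, which rules out pseudo-effectivity. This proves (1).

Each step is an isomorphism near the remaining singular points of the foliation, so (2) follows from Theorem \ref{t_flip}(2).

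In (3) we take $\alpha$ to be the class of a Cartier divisor, so that $Z$ and $X^+$ are projective. Assume that $X$ is $\QQ$-factorial and let $D$ be a divisor on $X$. By Theorem \ref{t_bpf}(1), $D+cK_\F$ is a pull-back from $Z$ for some $c\in\QQ$. Since $K_{\F^+}$ is $\QQ$-Cartier, so is the transform of $D$. Thus $X^+$ is $\QQ$-factorial. If $f$ contracts a divisor $E$, then $E\cdot R<0$ and some $K_\F+c'E$ is a pull-back, so $X^+=Z$. Hence the steps are the usual divisorial contractions and flips.
\end{proof}

\section{Foliations without flips}\label{s_ex}

We use the theorem of Daigle and Freudenburg \cite{DF99} that the derivation
\[
\delta=x^3\partial_s+s\partial_t+t\partial_u+x^2\partial_v
\]
of $\CC[x,s,t,u,v]$ has a kernel which is not finitely generated. We combine it with the classical transfer from $\mathbb G_a$ to ${\rm SL}_2$.

\begin{proof}[Proof of Theorem \ref{t_ex}]
Let $r=1$ in case (1) and $r=7$ in case (2). On ${\rm SL}_2\times\mathbb A^5$, where ${\rm SL}_2=\{ad-bc=1\}$, let $\CC^*$ act with weights
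\[
\begin{array}{cccc|ccccc}
a&b&c&d&x&s&t&u&v\\ \hline
1&r&-r&-1&-1&-4-r&-5-2r&-6-3r&-3-r
\end{array}
\]
The derivation $\rho=a\partial_c+b\partial_d+\delta$ is homogeneous of weight $r+1$ and generates a free action of $\mathbb G_a$. The quotient $V$ is an $\mathbb A^5$-bundle over $\{(a,b)\ne0\}$. Its fibre coordinates over $\{a\ne0\}$ and $\{b\ne0\}$ are
\[
y_a=\sum_i\frac{(-c/a)^i}{i!}\delta^iy\quad\text{and}\quad y_b=\sum_i\frac{(-d/b)^i}{i!}\delta^iy,\qquad y\in\{x,s,t,u,v\}.
\]
Let $X_0=V/\CC^*$, let $C=\PP(1,r)$ be its zero section, and let $\OO(k)$ be the sheaf of functions of weight $k$. If $r=1$ then $X_0$ is smooth. If $r=7$, the last five weights are prime to $7$, so the only singularity is a cyclic quotient point $P\in C$, at $a=0$.

\medskip

\emph{The contraction.} Let $j=0,1,2,3,1$ for $y=x,s,t,u,v$ respectively. The ten functions $a^jy_a$ and $b^jy_b$ are regular on $V$ and have negative weights. With $a$ and $b$, they embed $X_0$ as a closed subvariety of a direct sum of negative orbifold line bundles over $\PP(1,r)$, meeting the zero section in $C$. Hence there is a projective birational morphism $X_0\to Z_0$ onto a normal affine variety with exceptional locus $C$, and $\OO(1)$ is relatively ample.

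Let $A=\OO(V)=\bigoplus_kH^0(X_0,\OO(k))$. The action of ${\rm SL}_2$ on the vectors $(a,b)$ and $(c,d)$ commutes with $\rho$, and $A^{{\rm SL}_2}=\ker\delta$. By Hilbert's finiteness theorem, $A$ is not finitely generated. Since $A_{\ge0}$ is finitely generated, $A_{\le0}$ is not, and neither is any of its Veronese subrings. By \cite[Lemma 6.2]{KM98}, the contraction has no flip with respect to $\OO(-6)$.

\medskip

\emph{The foliation.} Choose a projective compactification $Z$ of $Z_0$ which is smooth away from the image of $C$, and extend the contraction to $f\colon X\to Z$ with $\exc f=C$. Let $M$ be a Weil divisor on $X$ which extends $\OO(-6)$. After adding the pull-back of a sufficiently ample divisor to $M$, we may assume that $f_*\bigl((T_X\otimes\OO_X(M))^{**}\bigr)$ is globally generated. A general section has only non-degenerate zeros on $X\setminus C$. It therefore defines a foliation $\F$ with $K_\F\sim M$, which is log canonical outside $C$ by \cite[Fact I.ii.4]{MP13}. We have $K_\F\cdot C<0$, and the flip does not exist. This proves (1).

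Let $r=7$. The orbifold normal bundle of $C$ is contained in a sum of negative line bundles. So our section restricts on $C$ to a section of $T_{\PP(1,7)}(-6)=\OO(2)$, that is, to a multiple of $a^2$. The derivation $a\partial_b+c\partial_d$ commutes with $\rho$ and has weight $-6$. It gives a section over $X_0$ which does not vanish identically on $C$. By global generation, neither does the general section. Thus $P$ is the only singular point of $\F$ on $C$, and (2) follows.
\end{proof}

\end{document}
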